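\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[2]{\medskip\noindent\textit{Step #1: #2.}}

\title[The anisotropic one-phase problem]
{The anisotropic one-phase problem has critical dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Figalli and Zhang recently studied the anisotropic Serrin problem in rough domains. Behind
their work lies a local question: how rough can a boundary carrying the overdetermined
condition be? For the Laplacian, energy minimizers first become singular in dimension seven.
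That theory rests on Weiss's monotonicity formula, which has no known anisotropic counterpart.

We determine the critical dimension for the anisotropic $p$-Laplacian, for every $1<p<\infty$.
For every smooth uniformly convex anisotropy, minimizers have smooth free boundary in the
plane, and in $\R^n$ their singular set has dimension strictly less than $n-2$. In $\R^3$, we
give explicit real-analytic, uniformly convex norms for which a double cone is minimizing.
The singularity persists for the torsion equation.
\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge2$ and $1<p<\infty$. By an \emph{anisotropy} we mean a positively $1$-homogeneous
function $H:\R^n\to[0,\infty)$ which, outside the origin, is positive and smooth and satisfies
$D^2(H^2)>0$. It need not be even. Set
\[
V(\xi):=\frac1pH(\xi)^p,\qquad \Delta_{H,p}u:=\Div\bigl(DV(\nabla u)\bigr),\qquad
\Lambda:=\frac{p-1}p .
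\]
Given an open set $D\subset\R^n$ and a constant $f\ge0$, the local form of Serrin's problem is
the following:\\
\emph{Find $u:D\to[0,\infty)$ such that}
\begin{equation}\label{system}
\Delta_{H,p}u=-f\ \text{ in }\{u>0\},\qquad
H(\nabla u)=1\ \text{ on }\Gamma(u):=D\cap\partial\{u>0\}.
\end{equation}
For $f=0$ this is the one-phase Bernoulli problem. The system \eqref{system} is the
Euler--Lagrange system of
\[
J(u;B):=\int_B\Bigl(V(\nabla u)-fu+\Lambda\one_{\{u>0\}}\Bigr)dx .
\]
A nonnegative $u\in W^{1,p}_{\rm loc}(D)$ is a \emph{minimizer} in $D$ if $J(u;B)\le J(v;B)$
for all balls $B\subset\subset D$ and all $v\ge0$ with $v-u\in W^{1,p}_0(B)$. A point of
$\Gamma(u)$ is \emph{regular} if, near that point, $\{u>0\}$ is one side of a smooth
hypersurface. The remaining points of $\Gamma(u)$ form the singular set $\Sing(u)$.

Suppose that $p=2$, $f=1$, $D=\R^n$, and that $\{u>0\}$ is a smooth bounded domain. Then this
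domain is a ball if $H$ is Euclidean, by Serrin \cite{S}, and a Wulff shape in general, by
Cianchi--Salani \cite{CS} and Wang--Xia \cite{WX}.

\subsection{Rough solutions and free boundary regularity}

Figalli and Zhang \cite{FZ1} extended Serrin's theorem to sets of finite perimeter with an
upper density bound, and Zhang \cite{Z} showed that such a hypothesis cannot simply be dropped.
Other proofs for Lipschitz domains appear in \cite{DZ,DR}; the second one shows that the
boundary is in fact smooth. In \cite{FZ2}, Figalli and Zhang treated the anisotropic Laplacian,
assuming Ahlfors--David regularity and a square-function bound for the $\beta$-numbers. They
point out that the earlier arguments are tied to the Laplacian, and that their main difficulty
is the lack of a $W^{2,2}$ estimate up to the boundary. One is thus led to ask how much
regularity the anisotropic system \eqref{system} produces by itself. Since even the isotropic
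system has singular solutions in $\R^3$ \cite{AC}, the basic form of this question concerns
minimizers.

For the Laplacian with $f=0$, the free boundary of a minimizer is smooth when $n=2$ by
Alt--Caffarelli \cite{AC}, when $n=3$ by Caffarelli--Jerison--Kenig \cite{CJK}, and when $n=4$
by Jerison--Savin \cite{JS}. De Silva and Jerison \cite{DJ} found a singular minimizer in
$\R^7$, and the recent preprint \cite{O} establishes smoothness for $n=5,6$. In $\R^3$, even
stable classical solutions are one-dimensional \cite{CFFS}. For $n\ge3$, the results on
minimizers start from the monotonicity formula of Weiss \cite{W}, which reduces the problem to
cones and gives the dimension bounds for the singular set.

No such formula is known for nonlinear operators, and much less has been proved for them.
Alt, Caffarelli and Friedman \cite{ACF} treated rotationally invariant, uniformly elliptic
integrands, with full regularity in the plane. For the $p$-Laplacian, Danielli and Petrosyan
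showed that $\mathscr H^{n-1}(\Sing(u))=0$ \cite{DP1}, and that $\Sing(u)=\emptyset$ if $n=2$
and $p>2-\varepsilon$ \cite{DP2}. Petrosyan \cite{P} reached $n=3$ for $p$ close to $2$. For
general $p$ and $H$ we know of no earlier bound of codimension two for the singular set, and of
no singular minimizer in dimension less than seven.

\subsection{Main results}

The first theorem holds for every anisotropy.

\begin{thm}\label{thm reg}
Let $H$ be an anisotropy, let $1<p<\infty$ and $f\ge0$, and let $u$ be a minimizer in
$D\subset\R^n$.
\begin{enumerate}
\item If $n=2$, then $\Sing(u)=\emptyset$. If in addition $D=\R^2$, $f=0$ and $0\in\Gamma(u)$,
then $u=(\xi\cdot x)_+$ for some $\xi$ with $H(\xi)=1$.
\item If $n\ge3$, then compact subsets of $\Sing(u)$ have upper Minkowski dimension at most
$n-2-\delta$, where $\delta=\delta(n,p,H)>0$.
\item If $p=2$, then $u\in W^{2,2}(\{u>0\}\cap D')$ for every open $D'\subset\subset D$.
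\end{enumerate}
\end{thm}

The second theorem shows that full regularity stops there. For $\xi=(\xi',\xi_3)\in\R^2\times\R$
and an even integer $q\ge4$, define
\begin{equation}\label{Hq}
H_q(\xi):=\Bigl(|\xi'|^q+|\xi_3|^q+\bigl(|\xi|/2\bigr)^q\Bigr)^{1/q}.
\end{equation}
The polynomial $H_q^q$ has positive definite Hessian outside the origin, so the norm $H_q$ is an
anisotropy.

\begin{thm}\label{thm sing}
Let $1<p<\infty$, $n=3$ and $H=H_q$, where $q\ge q_0(p)$ is large.
\begin{enumerate}
\item For $f=0$ there is a $1$-homogeneous minimizer $u_0$ in $\R^3$ with
\[
\{u_0>0\}=\{|x_3|<s_0|x'|\}\qquad\text{for some }s_0\in(0,\infty).
\]
\item For every $f>0$ there is a minimizer $u$ in a ball around the origin such that
$\Sing(u)=\{0\}$ and $u(r\,\cdot)/r\to u_0$ as $r\to0$.
\end{enumerate}
\end{thm}

Thus, for every $p$, the least dimension in which some anisotropy admits a singular minimizer
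is three.

\begin{rem}
For $n>3$, keep formula \eqref{Hq} with $\xi'=(\xi_1,\xi_2)$ and with $|\xi|$ the norm of
$\R^n$. By Fubini's theorem, $u_0(x_1,x_2,x_3)$ is a minimizer in $\R^n$, and its singular set
has dimension $n-3$. We do not know whether a dimension strictly between $n-3$ and $n-2$ can
occur. We also do not decide whether the Euclidean $p$-Laplacian has singular minimizers in
$\R^3$.
\end{rem}

\begin{rem}
For $p=2$ and $f=1$, the set $\Omega=\{u>0\}$ in Theorem~\ref{thm sing}(2) satisfies, near the
origin, the distributional equation and both geometric hypotheses of \cite{FZ2}. Indeed, its
boundary is asymptotic to a double cone and has curvature $O(1/|x|)$. So that class contains
singular energy minimizers already in $\R^3$, where the Laplacian has none. On the other hand,
Theorem~\ref{thm reg}(3) gives, for minimizers, the $W^{2,2}$ estimate discussed in \cite{FZ2}.
\end{rem}

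\begin{rem}
There is a parallel with hypersurfaces minimizing an anisotropic perimeter. These are smooth in
$\R^3$ by Almgren--Schoen--Simon \cite{ASS} (see also \cite{F}), and Morgan \cite{M} found a
singular one in $\R^4$. For the one-phase problem the threshold is one dimension lower.
\end{rem}

Here is the plan of the paper. Section~2 collects basic properties of minimizers. In Section~3
we prove Theorem~\ref{thm reg}. We compare $u$ with the maximum and the minimum of $u$ and a
localized translate of $u$. We take this device from Savin--Valdinoci \cite{SV}; the way it is
used is in the spirit of \cite{ASS,F}. It gives a second variation inequality that needs no
information on $\Gamma(u)$, and this inequality limits the number of balls in which $u$ is not
flat.

In Section~4 we prove Theorem~\ref{thm sing}. The function $u_0$ is the anisotropic analog of
the cone of Alt and Caffarelli \cite{AC}, which is not minimizing for the Laplacian. As
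$q\to\infty$ it tends to $(|x'|-|x_3|)_+$, which is calibrated by a divergence-free field for
the norm $\max\{|\xi'|,|\xi_3|\}$. For finite $q$ the calibration has a small defect. We absorb
the defect by a one-sided Hardy inequality that holds in three dimensions and fails in two.
The appendix adapts De Silva's flatness theorem to our operator.

\section{Preliminary results}

Outside Section~4, the constants $c,C$ depend only on $n,p,H$. If $u$ is a minimizer with
source $f$, then
\[
u_{x,r}(y):=\frac{u(x+ry)}r
\]
is a minimizer with source $rf$. We write
\[
\mathcal B(\xi,\zeta):=V(\xi+\zeta)-V(\xi)-DV(\xi)\cdot\zeta\ge0 .
\]
Homogeneity, Young's inequality and convexity give
\begin{equation}\label{young}
\mathcal B(\xi,-\xi)=\Lambda H(\xi)^p,\qquad V(\eta)+\Lambda\ge H(\eta)\ge DH(\xi)\cdot\eta .
\end{equation}
The eigenvalues of $D^2V(\xi)$ are comparable to $|\xi|^{p-2}$. Hence, for a large constant
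$k_0$,
\begin{equation}\label{barrier}
\Delta_{H,p}\bigl(e^{-k_0|x|^2}\bigr)>0>\Delta_{H,p}\bigl(-e^{-k_0|x|^2}\bigr)
\qquad\text{for }\tfrac12\le|x|\le1 .
\end{equation}
Minimizers are quasi-minima, so they are continuous \cite[Chapter~7]{G}, and they solve
$\Delta_{H,p}u=-f$ in $\{u>0\}$. There we may use the Harnack inequality \cite{Tr} and interior
$C^{1,\alpha}$ estimates \cite{To}. By Schauder theory, $u$ is smooth in
$\{u>0,\ \nabla u\ne0\}$.

The next lemma is the anisotropic version of facts from \cite{AC,DP1}.

\begin{lem}\label{basic}
Let $u$ be a minimizer in $B_2$, with $0\in\Gamma(u)$ and $f\le1$.
\begin{enumerate}
\item Let $x_0\in\Gamma(u)$, and let $\varphi\in C^2$ satisfy $\varphi(x_0)=0$ and
$\nabla\varphi(x_0)\ne0$. If $u\ge\varphi$ near $x_0$, then the inequalities
$\Delta_{H,p}\varphi>-f$ and $H(\nabla\varphi)>1$ cannot both hold at $x_0$. If
$u\le\varphi_+$ near $x_0$, then $\Delta_{H,p}\varphi<-f$ and $H(\nabla\varphi)<1$ cannot both
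hold at $x_0$.
\item $|\nabla u|\le L$ in $B_1$, where $L=L(n,p,H)$.
\item There is $c_0>0$ such that, if $B_r(x)\subset\subset B_2$, $rf\le c_0$ and $u\le c_0r$ in
$B_r(x)$, then $u=0$ in $B_{r/2}(x)$.
\item Let $u_k$ be a sequence of such minimizers, with sources $f_k\to0$. Then a subsequence
converges uniformly in $B_1$ to a minimizer $v$ in $B_1$ with zero source and $0\in\Gamma(v)$.
The convergence is also in $C^2_{\rm loc}(\{v>0,\ \nabla v\neq0\})$.
\end{enumerate}
\end{lem}

\begin{proof}
\textit{Step 1: Comparison.}
Suppose that the first assertion in (1) fails. Replace $\varphi$ by
$\varphi-\eta|x-x_0|^2+t$, with $0<t\ll\eta\ll1$. Both strict inequalities then hold in a small
ball $B$, and $E:=B\cap\{\varphi>u\}$ is nonempty and compactly contained in $B$. For
$v=\max\{u,\varphi\}$,
\[
J(u;B)-J(v;B)=\int_E(\Delta_{H,p}\varphi+f)(\varphi-u)
+\int_E\mathcal B(\nabla\varphi,\nabla u-\nabla\varphi)-\Lambda|E\cap\{u=0\}| .
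\]
This is positive by \eqref{young}, which contradicts minimality.

For the second assertion, replace $\varphi$ by $\varphi+\eta|x-x_0|^2-t$, and set
$v=\min\{u,\varphi_+\}$ and $\sigma=DV(\nabla\varphi)$. Then $u-v$ has compact support in $B$,
and it is not zero because $x_0\in\Gamma(u)$. Using convexity on $\{\varphi>0\}$ and
\eqref{young} on $\{\varphi\le0\}$, we get
\[
J(u;B)-J(v;B)\ge\int\bigl(\sigma\cdot\nabla(u-v)-f(u-v)\bigr)=-\int(\Div\sigma+f)(u-v)>0,
\]
again a contradiction.

\step{2}{Lipschitz bound}
Let $x\in B_1\cap\{u>0\}$, and let $d<1$ be its distance from $\{u=0\}$. Suppose that
$M:=u(x)/d$ is large. By the Harnack inequality, $u_{x,d}\ge cM$ in $B_{1/2}$. By
\eqref{barrier} and comparison, $u_{x,d}(y)\ge cM(e^{-k_0|y|^2}-e^{-k_0})$ for $|y|\ge1/2$.
Applying (1) at a zero of $u_{x,d}$ on $\partial B_1$ gives $M\le C$. The interior gradient
estimate now yields (2).

\step{3}{Nondegeneracy}
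Rescale so that $B_r(x)=B_1$. Let $\varphi=\eta(e^{-k_0/4}-e^{-k_0|x|^2})$, and let $\sigma$ be
a $C^1$ field equal to $DV(\nabla\varphi)$ for $|x|\ge1/2$, with $|\sigma|\le C\eta^{p-1}$. Fix
$\eta$ so small that $V(\xi)+\Lambda-\sigma\cdot\xi\ge\Lambda/2$ for all $\xi$. If $c_0$ is
small, then $v=\min\{u,\varphi_+\}$ is a competitor, and $\Div\sigma+f<0$ in
$B_1\setminus B_{1/2}$. As in Step~1,
\[
0\ge\frac\Lambda2|B_{1/2}\cap\{u>0\}|-\int(\Div\sigma+f)(u-v)
\ge\Bigl(\frac\Lambda2-Cc_0\Bigr)|B_{1/2}\cap\{u>0\}| .
\]
This proves (3).

\step{4}{Compactness}
The convergence follows from (2) and interior estimates, and (3) gives $0\in\Gamma(v)$. Let $w$
be a competitor for $v$ in $B\subset\subset B_1$, and let $\chi\in C_c^\infty(B;[0,1])$. Compare
$u_k$ with $(w+(1-\chi)(u_k-v))_+$. By lower semicontinuity and (2),
\[
J(v;B)\le J(w;B)+C\int_{B\cap\{\chi<1\}}(1+|\nabla w|^p).
\]
Letting $|B\cap\{\chi<1\}|\to0$ proves (4).
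\end{proof}

We say that $u$ is \emph{flat} in $B_r(x)$ if $x\in\Gamma(u)$, $rf\le\varepsilon_0^2$, and there
is $\xi$ with $H(\xi)=1$ such that
\[
(\xi\cdot y-\varepsilon_0)_+\le u_{x,r}(y)\le(\xi\cdot y+\varepsilon_0)_+\qquad\text{in }B_1 .
\]
The constant $\varepsilon_0$ is fixed by the next result, which is proved in the appendix.

\begin{prop}\label{flat}
There is $\varepsilon_0=\varepsilon_0(n,p,H)>0$ with the following property. If a minimizer $u$
is flat in $B_r(x)$, then $\{u>0\}\cap B_{r/2}(x)$ is the part of $B_{r/2}(x)$ lying above a
smooth graph, and $|D^2u|\le C/r$ in this set.
\end{prop}

\section{Proof of Theorem~\ref{thm reg}}

Set $\mathcal A:=D^2V(\nabla u)$ on $\{u>0,\ \nabla u\neq0\}$. For a $C^1$ function $\psi$ with
compact support in this open set, define
\[
\mathcal K_u(\psi):=\int\mathcal A\nabla|\nabla u|\cdot\nabla\psi\,dx .
\]

\subsection{A second variation inequality}

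\begin{lem}\label{second}
Let $u$ be as in Lemma~\ref{basic}, and let $U:=B_{1/2}\cap\{u>0,\ \nabla u\ne0\}$. Then
\[
\mathcal K_u(\psi)^2\le C\int\mathcal A\nabla\psi\cdot\nabla\psi\,dx
\qquad\forall\,\psi\in C^1_c(U).
\]
\end{lem}

\begin{proof}
All energies are computed in $B_1$. Fix a unit vector $e$ and a cutoff $\chi\in C_c^\infty(B_1)$
equal to $1$ on $B_{1/2}$. Put $u_t(x):=u(x+t\chi(x)e)$. A change of variables and the
homogeneity of $V$ show that $t\mapsto J(u_t)$ is $C^2$ near $0$, with second derivative bounded
in terms of $L$. This function is minimal at $t=0$, so $J(u_t)\le J(u)+Ct^2$.

Let $m_t:=\max\{u,u_t\}$. We have $J(m_t)+J(\min\{u,u_t\})=J(u)+J(u_t)$, and $\min\{u,u_t\}$ is
a competitor. Therefore $J(m_t)\le J(u)+Ct^2$. For small $t>0$, the function $m_t+t\psi$ is also
a competitor, and it has the same positivity set as $m_t$. Hence
\[
-Ct^2\le J(m_t+t\psi)-J(m_t)=\int\bigl(V(\nabla m_t+t\nabla\psi)-V(\nabla m_t)-tf\psi\bigr).
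\]
Near the support of $\psi$, the quotients $(m_t-u)/t$ are uniformly Lipschitz and converge in
$W^{1,2}$ to $(\partial_eu)_+$. Expand $V$ to second order at $\nabla u$. The terms of order $t$
cancel by the equation, so letting $t\to0$ gives
\[
-C\le\int\mathcal A\nabla(\partial_eu)_+\cdot\nabla\psi
+\frac12\int\mathcal A\nabla\psi\cdot\nabla\psi .
\]
The average of $(\partial_eu)_+$ over $e\in\mathbb S^{n-1}$ is $c(n)|\nabla u|$. To conclude, we
average over $e$, replace $\psi$ by $a\psi$, and optimize over $a\in\R$.
\end{proof}

\subsection{Test functions in non-flat balls}

\begin{lem}\label{test}
There is $\kappa\in(0,1)$ with the following property. Let $u$ be a minimizer in $B_2$, with
$0\in\Gamma(u)$ and $f\le\kappa$. Assume that $u$ is not flat in $B_s$ for any
$s\in[\kappa,1]$. Then there is
\[
\psi\in C_c^1\bigl(B_1\cap\{u>\kappa,\ |\nabla u|>\kappa\}\bigr)
\quad\text{with}\quad|\nabla\psi|\le1\quad\text{and}\quad\mathcal K_u(\psi)\ge\kappa .
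\]
\end{lem}

\begin{proof}
Suppose that $u_k$ is a counterexample for $\kappa=1/k$, and let $v$ be the limit given by
Lemma~\ref{basic}(4). If $\mathcal K_v(\psi)\ne0$ for some $\psi$, then a multiple of $\psi$
works for $u_k$ when $k$ is large. So $\mathcal K_v=0$. In other words, on
$\{v>0,\ \nabla v\ne0\}$ the function $|\nabla v|$ is annihilated by
$L_{\mathcal A}:=\Div(\mathcal A\nabla\,\cdot)$, where now $\mathcal A=D^2V(\nabla v)$. The same
is true of each $\partial_iv$. Applying $L_{\mathcal A}$ to the identity
$|\nabla v|^2=\sum_i(\partial_iv)^2$, we find
\[
\sum_i\mathcal A\nabla\nu_i\cdot\nabla\nu_i=0,\qquad\text{where }\nu:=\nabla v/|\nabla v| .
\]
Thus, locally on this set, $v$ depends on one variable, and the equation forces it to be affine.
Since $\nabla v$ is continuous in $\{v>0\}$, it is constant on each component of $\{v>0\}$.

If $v$ equals the affine function $\ell$ on such a component, then the component is open and
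relatively closed in the convex set $B_1\cap\{\ell>0\}$, so the two coincide. The components are
therefore disjoint caps of $B_1$, and only finitely many meet $B_{1/2}$. Consequently, in some
ball $B_{2s}$, the set $\{v>0\}$ consists of one half-ball or of two opposite half-balls.

In the second case $v>0$ a.e.\ in $B_{2s}$, so no competitor increases the volume term. Then
$\Delta_{H,p}v=0$ in $B_{2s}$, and $v(0)=0$ contradicts the Harnack inequality. Hence
$v=(\xi\cdot x)_+$ in $B_{2s}$. Lemma~\ref{basic}(1), applied with
$\varphi=(1\mp\eta)\xi\cdot x\pm(\xi\cdot x)^2$, gives $H(\xi)=1$. By uniform convergence and
Lemma~\ref{basic}(3), $u_k$ is flat in $B_s$ for large $k$. This is a contradiction.
\end{proof}

\subsection{Conclusion via a packing estimate}

\begin{proof}[Proof of Theorem~\ref{thm reg}]
After rescaling, we may assume that $u$ is a minimizer in $B_2$, with $0\in\Gamma(u)$ and
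$f\le\kappa$. For $r>0$ define
\[
\Gamma_r:=\{x\in\Gamma(u)\cap B_{1/4}:\ u\text{ is not flat in }B_s(x)
\text{ for any }s\in[r,1]\}.
\]
By Proposition~\ref{flat}, every $\Gamma_r$ contains $\Sing(u)\cap B_{1/4}$.

\step{1}{Packing}
Let $m$ be a large integer, let $r\le r_*:=\kappa2^{-m-3}$, and put $s_j:=2^{-j-3}$ for
$1\le j\le m$. Choose a maximal $2s_j$-separated set $\{x_{ji}\}_{i\le N_j}$ in $\Gamma_r$.
Apply Lemma~\ref{test} to $u_{x_{ji},s_j}$ and scale back. This gives functions $\psi_{ji}$
supported in
\[
B_{s_j}(x_{ji})\cap\{\kappa s_j<u\le Ls_j,\ |\nabla u|>\kappa\},
\]
with $|\nabla\psi_{ji}|\le1/s_j$ and $\mathcal K_u(\psi_{ji})\ge\kappa s_j^{n-2}$. For fixed $j$
the supports are disjoint. As $j$ varies, the constraint on $u$ bounds their overlap by $C$.
Moreover $|\mathcal A|\le C$ on them. Set $\Sigma:=\sum_jN_js_j^{n-2}$. Lemma~\ref{second},
applied to $\sum_{j,i}\psi_{ji}$, gives $(\kappa\Sigma)^2\le C\Sigma$. Therefore
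\[
\sum_{j=1}^mN_js_j^{n-2}\le C,
\]
with $C$ independent of $m$. Fix $m$ large, and choose $j$ with $N_js_j^{n-2}\le C/m$. With
$\theta:=8s_j\in[2^{-m},1/2]$, we have covered $\Gamma_r$ by $N$ balls of radius $\theta/4$
centered in $\Gamma_r$, where
\begin{equation}\label{cover}
N\theta^{n-2}\le\tfrac12 .
\end{equation}

\step{2}{The plane}
If $n=2$, then \eqref{cover} forces $N=0$, so $\Gamma_{r_*}=\emptyset$ and there are no singular
points. If moreover $D=\R^2$ and $f=0$, we apply this to $u_{0,R}$. We find that $u$ is flat in
arbitrarily large balls around the origin, so $D^2u=0$ in $\{u>0\}$ by Proposition~\ref{flat}.
Together with flatness and Lemma~\ref{basic}(1), this proves (1).

\step{3}{Iteration}
Let $\delta:=1/m$. Then \eqref{cover} gives $N\theta^{n-2-\delta}\le1$. Whenever a ball
$B_{\varrho/4}(x)$ of the cover satisfies $r/\varrho\le r_*$, replace it by the balls obtained by
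applying Step~1 to $u_{x,\varrho}$. This does not increase $\sum\varrho^{n-2-\delta}$. The
process stops when all the numbers $\varrho$ are comparable to $r$. Hence
\begin{equation}\label{mink}
\Gamma_r\text{ is covered by at most }Cr^{-(n-2-\delta)}\text{ balls of radius }r,
\qquad0<r\le2,
\end{equation}
the case $r>r_*$ being trivial. This proves (2).

\step{4}{The Hessian}
Let $p=2$. For $x\in B_{1/8}\cap\{u>0\}$, let $y\in\Gamma(u)$ be a nearest zero of $u$, and put
$d:=|x-y|$. Let $r(x)\le2$ be the least dyadic number $r\ge4d$ with $y\in\Gamma_r$. If
$r(x)\ge8d$, then $y\notin\Gamma_{r(x)/2}$, and Proposition~\ref{flat} gives
$|D^2u(x)|\le C/r(x)$. Otherwise $d$ is comparable to $r(x)$, and the interior estimate for the
uniformly elliptic equation gives $\int_{B_{d/2}(x)}|D^2u|^2\le Cd^{n-2}$. By \eqref{mink}, the
set $\{r(x)=r\}$ thus contributes at most $Cr^\delta$ to $\int|D^2u|^2$. Summing over dyadic $r$
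proves (3).
\end{proof}

\section{Proof of Theorem~\ref{thm sing}}

In this section $H=H_q$. Unless stated otherwise, constants depend only on $p$, and
\emph{not on $q$}. We write $x=(x',z)$, $\rho=|x'|$, $e_\rho=(x'/\rho,0)$ and $s=z/\rho$. Note
that
\begin{equation}\label{Hinf}
H_q\ge H_\infty:=\max\{|\xi'|,|\xi_3|\},\qquad H_q/H_\infty\to1\ \text{ uniformly as }q\to\infty .
\end{equation}
We use the convex increasing function $\Phi(t):=t^2/(1+t)$ on $[0,\infty)$. It is comparable to
$\min\{t,t^2\}$, and $\Phi(at)\le a^2\Phi(t)$ for $a\ge1$.

\subsection{A criterion for minimality}

\begin{lem}\label{coercive}
Let $\frac12\le H(\xi)\le2$ and $N=DH(\xi)$. Then
\[
\mathcal B(\xi,\zeta)\ge c\,\Phi\bigl(|N'||\zeta'|+|N_3||\zeta_3|\bigr)\qquad\forall\,\zeta\in\R^3 .
\]
\end{lem}

\begin{proof}
By homogeneity we may take $H(\xi)=1$. Let $(y_1,y_2,y_3)(\eta):=(|\eta'|,|\eta_3|,|\eta|/2)$,
and define a Euclidean norm by
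\[
\|\eta\|^2:=\sum_iy_i(\xi)^{q-2}y_i(\eta)^2=:\alpha|\eta'|^2+\beta\eta_3^2 .
\]
By H\"older's inequality, $\|\eta\|\le H(\eta)$, with equality at $\eta=\xi$. In particular
$N=(\alpha\xi',\beta\xi_3)$. Since $\|\xi\|=1$, it follows that $|N'|^2\le\alpha$ and
$N_3^2\le\beta$. By the usual convexity inequality for the $p$-th power of a Euclidean norm,
\[
\mathcal B(\xi,\zeta)\ge\frac{\|\xi+\zeta\|^p-1}p-N\cdot\zeta
\ge c\|\zeta\|^2(1+\|\zeta\|)^{p-2}\ge c\,\Phi(\|\zeta\|).
\]
Finally, $\sqrt2\,\|\zeta\|\ge|N'||\zeta'|+|N_3||\zeta_3|$.
\end{proof}

\begin{prop}\label{criterion}
There is $\varepsilon=\varepsilon(p)>0$ with the following property. Let $u=u(\rho,|z|)\ge0$ be
Lipschitz in $\{\rho<1\}$, and let
\[
\Omega:=\{u>0\}=\{|z|<h(\rho)\},\qquad h\in C^2((0,1)),\quad h(0^+)=0 .
\]
Assume that, away from the origin, $u$ is $C^2$ in $\overline\Omega$ and solves \eqref{system}.
For $z\ge0$ write $DH(\nabla u)=\lambda e_\rho-\mu e_z$, and let $\lambda_0(\rho),\mu_0(\rho)$
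be the values of $\lambda,\mu$ at $z=h(\rho)$. Suppose that, in $\Omega\cap\{z>0\}$,
\begin{enumerate}
\item[(a)] $\lambda\ge\frac14$, $\mu\ge\frac s2$, $u\ge\frac\rho4$ and $x\cdot\nabla u\ge0$
where $s\le\frac12$;
\item[(b)] $\mu\ge\frac18$ and $\partial_zu\le-\frac12$ where $s\ge\frac14$;
\item[(c)] $u\le2\rho$ and $|1-H(\nabla u)^p|\le\varepsilon u/\rho$;
\item[(d)] $|h'-1|+|\lambda_0|+\rho|\lambda_0'|+|\mu_0-1|+f\le\varepsilon$.
\end{enumerate}
Then $u$ is a minimizer in $B_1$.
\end{prop}

\begin{proof}
Let $v=u+\varphi\ge0$, where $\varphi\in W^{1,p}_0(B_1)$ is extended by zero. Let
$Z:=\{|z|>h(\rho)\}$.

\step{1}{An approximate calibration}
Set $\sigma:=DV(\nabla u)$ in $\Omega$, and
\[
\sigma:=\lambda_0(\rho)\Bigl(2-\frac{|z|}{h(\rho)}\Bigr)_+e_\rho
-\mu_0(\rho)\operatorname{sign}(z)\,e_z\qquad\text{in }Z .
\]
This field is bounded, and it is continuous across $\partial\Omega\setminus\{0\}$. Its divergence
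is therefore a function. It equals $-f$ in $\Omega$, and (d) gives
\begin{equation}\label{divZ}
|\Div\sigma|\le\frac{C\varepsilon}\rho\,\one_{\{|z|<2h\}}\qquad\text{in }Z .
\end{equation}
Put $e(v):=V(\nabla v)+\Lambda\one_{\{v>0\}}-\sigma\cdot\nabla v$. This vanishes a.e.\ on
$\{v=0\}$. In $\Omega$ we have $e(u)=\Lambda(1-H(\nabla u)^p)$, and in $\Omega\cap\{v>0\}$ we
have $e(v)-e(u)=\mathcal B(\nabla u,\nabla\varphi)$. Integrating $\sigma\cdot\nabla\varphi$ by
parts, we obtain
\begin{equation}\label{identity}
J(v;B_1)-J(u;B_1)=\mathcal D-\Lambda\int_{\Omega\cap\{v=0\}}\bigl(1-H(\nabla u)^p\bigr)
-\int_Z(\Div\sigma+f)\,v,
\end{equation}
where
\[
\mathcal D:=\int_{\Omega\cap\{v>0\}}\mathcal B(\nabla u,\nabla\varphi)+\int_{Z\cap\{v>0\}}e(v).
\]
We shall show that $\mathcal D\ge0$, and that the last two terms of \eqref{identity} are at most
$C\varepsilon\mathcal D$ in absolute value. This proves the proposition. The two half-spaces are
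treated in the same way, so we work in $\{z>0\}$.

\step{2}{The integrand in $Z$}
We claim that
\begin{equation}\label{eZ}
e(v)\ge c\,\bigl(\partial_zv+\tfrac12\bigr)_+\qquad\text{in }Z\cap\{v>0\}.
\end{equation}
Here $\sigma$ is a convex combination of the vectors $\pm\lambda_0e_\rho-\mu_0e_z$, both of which
are values of $DH$. So $e(v)\ge0$ by \eqref{young}. Next, put $t=H(\nabla v)$ and
$Y(t)=t^p/p+\Lambda-t\ge0$. By (d) and \eqref{Hinf},
\[
e(v)\ge Y(t)+(1-2\varepsilon)t+\partial_zv,\qquad|\partial_zv|\le t .
\]
If $t\ge3/4$, the right-hand side of the first inequality is at least $\partial_zv+1/2$. If
$t<3/4$, it is at least $Y(3/4)-2\varepsilon\ge c$. This proves \eqref{eZ}.

\step{3}{A one-sided Hardy inequality}
The quantity $\mathcal D$ gives no control on $\nabla\varphi$ in $\{v=0\}$. However,
$|\varphi|=u$ on that set, so there $|\varphi|$ does not decrease in any direction in which $u$
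does not decrease.

Let $\Omega_0:=\{0<z<\rho/2\}$ and $G:=|\partial_r\varphi|\one_{\{v>0\}}$, where $r=|x|$. By (a)
and the observation just made, $-\partial_r|\varphi|\le G$ a.e.\ in $\Omega_0$. Therefore
\[
\frac{|\varphi(x)|}{|x|}\le\int_1^\infty G(tx)\,dt\qquad\text{for a.e.\ }x\in\Omega_0 .
\]
Jensen's inequality for the probability density $\frac12t^{-3/2}$ on $(1,\infty)$ gives
\[
\Phi\Bigl(\frac{|\varphi(x)|}{|x|}\Bigr)\le\int_1^\infty2t^{3/2}\,\Phi(G(tx))\,dt .
\]
Integration over $x\in\Omega_0$ produces the Jacobian factor $t^{-3}$, so the integral in $t$
converges. This is the point at which the dimension matters. Also, by (a),
$|\partial_r\varphi|\le|\nabla'\varphi|+s|\partial_z\varphi|
\le4(\lambda|\nabla'\varphi|+\mu|\partial_z\varphi|)$. Lemma~\ref{coercive} applies because of
(c), and we get
\begin{equation}\label{hardy}
\int_{\Omega_0}\Phi\Bigl(\frac{|\varphi|}{|x|}\Bigr)\le4\int_{\Omega_0}\Phi(G)\le C\mathcal D .
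\end{equation}

Now let $M(x'):=\sup\{|\varphi(x',z)|:\ \rho/2\le z\le h(\rho)\}$. By (b) and the same
observation, $\partial_z|\varphi|\le|\partial_z\varphi|\one_{\{v>0\}}$ for $\rho/4<z<h$. Hence
\[
M(x')\le\frac4\rho\int_{\rho/4}^{\rho/2}|\varphi|\,dz
+\int_{\rho/4}^{h}|\partial_z\varphi|\one_{\{v>0\}}\,dz .
\]
Jensen's inequality, \eqref{hardy}, and Lemma~\ref{coercive} with $\mu\ge1/8$ yield
\begin{equation}\label{trace}
\int\rho\,\Phi(M/\rho)\,dx'\le C\mathcal D .
\end{equation}

\step{4}{The error in $\Omega$}
On $\Omega_0\cap\{v=0\}$ we have $|\varphi|=u\ge\rho/4$. So this set has measure at most
$C\mathcal D$, by \eqref{hardy}. On $\{\rho/2<z<h\}\cap\{v=0\}$ we have $u\le\min\{M,2\rho\}$ and
$|\partial_zu|\ge1/2$. Thus, on each vertical line,
\[
\int_{\{\rho/2<z<h,\ v=0\}}\frac u\rho\,dz\le\frac{\min\{M,2\rho\}^2}\rho\le C\rho\,\Phi(M/\rho).
\]
By (c) and \eqref{trace}, the integral over $\Omega\cap\{v=0\}$ in \eqref{identity} is at most
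$C\varepsilon\mathcal D$ in absolute value.

\step{5}{The error in $Z$}
For a.e.\ $x'$ define
\[
E(x'):=\int_{\{z>h,\ v>0\}}\bigl(\partial_zv+\tfrac12\bigr)_+dz,\qquad
\ell(x'):=|\{z>h:\ v>0\}|,\qquad T:=M+E .
\]
By \eqref{eZ}, $\int E\,dx'\le C\mathcal D$. Since $v(x',h)\le M$, we have $v\le T$ for $z>h$.
Since $v$ vanishes in $Z$ for $z>1$, we also have $\ell\le1$ and
$-M\le\int_h^\infty\partial_zv\,dz\le E-\ell/2$, that is, $\ell\le2T$. Using \eqref{divZ},
$f\le\varepsilon$ and $\rho\le1$, we get
\[
\int_h^\infty(|\Div\sigma|+f)\,v\,dz\le C\varepsilon\,T\min\Bigl\{\frac T\rho,1\Bigr\}
\le C\varepsilon\bigl(\rho\,\Phi(M/\rho)+E\bigr).
\]
Integrating in $x'$ and using \eqref{trace} completes the proof.
\end{proof}

\subsection{The cone}

\begin{proof}[Proof of Theorem~\ref{thm sing}(1)]
\textit{Step 1: The profile.}
We look for a solution of $\Delta_{H,p}u=0$ of the form $u=\rho\,g(s)$. Write
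\[
\nabla u=ae_\rho-be_z,\qquad b=-g',\qquad a=g+sb,\qquad w=H(\nabla u).
\]
As before, $DH(\nabla u)=\lambda e_\rho-\mu e_z$. Set
\[
P:=w^{p-1}\lambda,\qquad S:=w^{p-1}\mu,\qquad K:=sP+S,\qquad\mathbf t:=se_\rho-e_z .
\]
Then $(\nabla u)'=b'\,\mathbf t$ and $K=DV(\nabla u)\cdot\mathbf t$. The equation reads
$sP'+S'=P$. With $\mathcal A=D^2V(\nabla u)$, it takes either of the equivalent forms
\begin{equation}\label{ode}
-g''=b'=\frac P{\mathcal A\mathbf t\cdot\mathbf t},\qquad\qquad K'=2P .
\end{equation}
We solve it with $g(0)=1$ and $g'(0)=0$. The solution is even, and we consider $s\ge0$. While
$g\ge0$ we have $a>0$, $P>0$ and $g''<0$. For fixed $q$ the right-hand side grows at most
linearly in $|\nabla u|$, so there is no blow-up. Hence $g$ is smooth up to a first zero
$s_0<\infty$.

Since $\mathcal A\nabla u=(p-1)DV(\nabla u)$, the Cauchy--Schwarz inequality for $\mathcal A$
gives $(p-1)K^2\le w^p\,\mathcal A\mathbf t\cdot\mathbf t$. Also $w^{p-1}w'=b'K$. Combining these
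facts with \eqref{ode}, we find
\begin{equation}\label{cs}
0<b'\le\frac{w\lambda}{(p-1)(s\lambda+\mu)^2},\qquad
0\le\frac{w'}w\le\frac{\lambda}{(p-1)(s\lambda+\mu)}\qquad\text{on }(0,s_0].
\end{equation}
The ratio $\omega:=b/a$ satisfies
\[
\omega'=\frac{b'g}{a^2}\ge0,\qquad g=a(1-s\omega),\qquad s_0\,\omega(s_0)=1 .
\]
The numbers $\lambda,\mu$ depend only on $\omega$. By convexity and homogeneity of $H$,
$\lambda$ decreases and $\mu$ increases with $\omega$. We now let $q\to\infty$. By convexity and
\eqref{Hinf}, for each $\eta>0$ we have, uniformly,
\begin{equation}\label{faces}
(\lambda,\mu)\to(1,0)\ \text{ on }\{\omega\le1-\eta\},\qquad
(\lambda,\mu)\to(0,1)\ \text{ on }\{\omega\ge1+\eta\}.
\end{equation}

\step{2}{The gradient stays near the edge $\{\omega=1\}$}
Where $\omega\ge1+\eta$ we have $s\le1$ and $w\le Cb$. There, \eqref{cs} and \eqref{faces} give
$\omega'\le b'/a=o(1)\,\omega$. Since $\eta$ is arbitrary,
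\[
\omega\le1+o(1)\quad\text{and}\quad w=(1+o(1))a\quad\text{on }[0,s_0],\qquad s_0\ge1-o(1).
\]
Next, fix any $s_1>0$ so small that $(1-s_1)^{1-p}<2$. Suppose that $\omega(s_1)\le1-\eta$ along
a subsequence. On $[s_1/2,s_1]$, we then have $K'/K=2\lambda/(s\lambda+\mu)\to2/s$, so
$K(s_1)/K(s_1/2)\to4$. On the other hand, $K=(1+o(1))a^{p-1}s$ on this interval. Moreover
$1\le a\le(1-s_1)^{-1}$ there, because $a'=sb'\ge0$ and $g\le1$. So the same ratio is at most
$2(1-s_1)^{1-p}+o(1)$, a contradiction. We conclude that $\omega\to1$ uniformly on $[s_1,s_0]$
for every $s_1>0$, and that $s_0\to1$.

\step{3}{The limit}
We have $-g'/g=\omega/(1-s\omega)$ and $a=g/(1-s\omega)$. Hence
\[
g\to1-s,\qquad a\to1,\qquad w\to1
\]
uniformly on compact subsets of $[0,1)$. Euler's identity reads $w^p=aP+bS=gP+bK$, so
\eqref{ode} gives $(K/g^2)'=2w^p/g^3$, with $K(0)=0$. On the same compact sets, therefore,
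\[
K\to1-(1-s)^2,\qquad P=\frac{w^p-bK}g\to1-s,\qquad\frac Ss=\frac2s\int_0^sP-P\to1
\]
uniformly. Recall that $\lambda\ge0$ decreases, and that $\mu\le H(e_z)=1+o(1)$ increases. Thus
the convergence extends up to the free boundary:
\begin{equation}\label{limit}
\lambda-(1-s)\to0,\qquad\mu/s\to1\qquad\text{uniformly on }(0,s_0].
\end{equation}
By \eqref{cs} and \eqref{limit}, $0\le w'/w\le C\eta+o(1)$ on $[1-\eta,s_0]$. Since $\eta$ is
arbitrary, $w\to1$ uniformly on $[0,s_0]$, and
\begin{equation}\label{wlim}
0\le w(s_0)-w(s)\le o(1)\,(s_0-s)\le o(1)\,g(s)\qquad\text{on }[0,s_0].
\end{equation}
The last inequality uses the concavity of $g$. In particular, $b=a\omega\to1$ uniformly on
$[1/4,s_0]$.

\step{4}{Conclusion}
Define $u_0:=\rho\,g(z/\rho)/w(s_0)$ for $|z|<s_0\rho$, and $u_0:=0$ elsewhere. This function
solves \eqref{system} with $f=0$ away from the origin. It has $h=s_0\rho$, constant $\lambda_0$,
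and $x\cdot\nabla u_0=u_0$. By Step~3, the inequalities in (a) and (b) of
Proposition~\ref{criterion}, as well as $u_0\le2\rho$, hold with a fixed margin for large $q$. By
\eqref{limit} and \eqref{wlim}, conditions (c) and (d) hold with $\varepsilon/2$ in place of
$\varepsilon$. So $u_0$ is a minimizer in $B_1$ and, by homogeneity, in $\R^3$.
\end{proof}

\subsection{Adding the source term}

We perturb the cone as Caffarelli, Hardt and Simon \cite{CHS} did for minimal hypersurfaces. We
use the following result of Maz'ya and Plamenevskii \cite{MP}. Consider a second-order elliptic
operator with an oblique boundary condition on a closed strip $\Pi=\R\times I$. Assume that all
coefficients are smooth and independent of $\tau\in\R$, and let $0<\alpha<1$. Then, for all
$\gamma$ outside a discrete subset of $\R$, the boundary value problem defines an isomorphism
\begin{equation}\label{iso}
e^{-\gamma\tau}C^{2,\alpha}(\Pi)\longrightarrow
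e^{-\gamma\tau}\bigl(C^{0,\alpha}(\Pi)\times C^{1,\alpha}(\partial\Pi)\bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm sing}(2)]
Fix $q$ as above. Constants may now depend on $q$. By scaling, it is enough to treat one small
value $f>0$.

\step{1}{Hodograph coordinates}
Since $\partial_\rho u_0>0$ up to the free boundary, the equation $u_0(\rho,z)=t$ defines
$\rho=R_0(t,z)$. This function is smooth, positive and $1$-homogeneous on
$\{t\ge0\}\setminus\{0\}$. In general, if $u(R(t,z),z)=t$ and $R_t>0$, then
$\nabla u=(e_\rho-R_ze_z)/R_t$, and \eqref{system} becomes
\[
a_{ij}(\nabla R)\,\partial_{ij}R-\frac{a_0(\nabla R)}R=f\quad\text{in }\{t>0\},\qquad
R_t=H(e_\rho-R_ze_z)\quad\text{on }\{t=0\}.
\]
The coefficients are smooth, $(a_{ij})$ is positive definite, and the boundary condition is
oblique. Write
\[
(t,z)=e^{-\tau}(\cos\vartheta,\sin\vartheta),\qquad R=R_0+e^{-\tau}y(\tau,\vartheta),\qquad
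|\vartheta|\le\pi/2 .
\]
After we multiply the interior equation by $e^{-\tau}$, the system takes the form
\[
\mathcal Ly=\mathcal Q(y)+(fe^{-\tau},0).
\]
Here $\mathcal L$ is a boundary value problem of the kind described above. The remainder
$\mathcal Q$ is independent of $\tau$, and it vanishes to second order at $y=0$ as a map from
$C^{2,\alpha}$ to $C^{0,\alpha}\times C^{1,\alpha}$.

\step{2}{A fixed point}
Choose $\gamma\in(0,1)$ for which \eqref{iso} is an isomorphism. Let $\chi(\tau)$ be smooth,
equal to $0$ for $\tau\le-3$ and to $1$ for $\tau\ge-2$. The weight $e^{-\gamma\tau}$ is bounded
on the support of $\chi$. So, for small $f$, the map
\[
y\mapsto\mathcal L^{-1}\bigl[\chi\,\mathcal Q(y)+(\chi fe^{-\tau},0)\bigr]
\]
is a contraction on a ball of radius $Cf$ in $e^{-\gamma\tau}C^{2,\alpha}(\Pi)$. Its fixed point
is even in $\vartheta$, by uniqueness, and it solves the system for $\tau\ge-2$. Since $R_0$ is
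close to $t+|z|$, this defines a solution $u$ of \eqref{system} in $\{\rho<1\}\setminus\{0\}$.

\step{3}{Minimality}
At points with the same coordinates $(t,z)$, the quantities $s$, $u/\rho$, $\nabla u$ and
$\rho D^2u$ differ from those of $u_0$ by $O(f\rho^\gamma)$. The change in $\mu$ vanishes at
$z=0$, so it is $O(f)s$. The change in $H(\nabla u)$ vanishes at $t=0$, so it is $O(f)u/\rho$.
Thus (a)--(d) still hold for small $f$, and $u$ is a minimizer in $B_1$ by
Proposition~\ref{criterion}. Its blow-up at the origin is $u_0$, so $0\in\Sing(u)$. Elsewhere the
free boundary is $C^2$, hence regular by Proposition~\ref{flat}.
\end{proof}

\appendix
\section{Flat free boundaries are smooth}

We prove Proposition~\ref{flat} by the method of De Silva \cite{D}. Minimality enters only
through the equation in $\{u>0\}$ and Lemma~\ref{basic}(1).

Let $H(\xi)=1$. After a linear change of variables, which is bounded together with its inverse,
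we may assume that $\xi=e_n$ and $D^2V(e_n)=(p-1)I$. Then $DH(e_n)=e_n$. The transformed
anisotropies form a compact family.

\step{1}{A partial Harnack inequality}
Let $\varepsilon$ be small, $f\le\varepsilon^2$ and $a\ge-\varepsilon$. Suppose that
\[
(x_n+a)_+\le u\le(x_n+a+\varepsilon)_+\qquad\text{in }B_1 .
\]
We claim that one of the two bounds improves by $c\varepsilon$ in $B_{1/20}$.

Let $\bar x=e_n/5$. By the interior $C^{1,\alpha}$ estimate, $\nabla u$ is close to $e_n$ in
$B_{1/10}(\bar x)$. So $u-x_n-a$ solves there a uniformly elliptic linear equation with
right-hand side $-f$. By the Harnack inequality, either $u\ge x_n+a+c\varepsilon$ or
$u\le x_n+a+(1-c)\varepsilon$ throughout $B_{1/20}(\bar x)$.

On the annulus $A=\{1/20\le|x-\bar x|\le3/4\}$, let $\psi=e^{-k|x-\bar x|^2}-e^{-9k/16}$, with
$k$ so large that $\Delta\psi>0$. Define
\[
\varphi^-=x_n+a+c\varepsilon\psi,\qquad\varphi^+=x_n+a+\varepsilon-c\varepsilon\psi .
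\]
For small $\varepsilon$ we have $\Delta_{H,p}\varphi^->0$ and $\Delta_{H,p}\varphi^+<-f$ in $A$.
On $A\cap\Gamma(u)$ we have $x_n\le\varepsilon$, so $\partial_n\psi$ is bounded below by a
positive constant and $H(\nabla\varphi^-)>1>H(\nabla\varphi^+)$.

In the first alternative, $\varphi^--u\le0$ on $\partial A$. A positive maximum cannot be
attained in $\{u>0\}$, by the equation. It cannot be attained in the interior of $\{u=0\}$,
because $\nabla\varphi^-\neq0$. It cannot be attained on $\Gamma(u)$, by Lemma~\ref{basic}(1).
Hence $u\ge\varphi^-$ in $A$. In the second alternative, the same argument gives
$u\le\varphi^+$ on $A\cap\overline{\{u>0\}}$. This proves the claim.

\step{2}{Improvement of flatness}
Let $u_k$ be minimizers with $0\in\Gamma(u_k)$, $f_k\le\varepsilon_k^2$ and
$(x_n-\varepsilon_k)_+\le u_k\le(x_n+\varepsilon_k)_+$ in $B_1$, where $\varepsilon_k\to0$.
Consider $w_k:=(u_k-x_n)/\varepsilon_k$ on $\overline{\{u_k>0\}}\cap B_{1/2}$. Iterating Step~1
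around each point of this set gives a uniform H\"older estimate for $w_k$ down to scale
$C\varepsilon_k$. So the graphs of a subsequence converge to the graph of a continuous function
$w$ on $B_{1/2}\cap\{x_n\ge0\}$, with $|w|\le1$ and $w(0)=0$.

Suppose that a quadratic polynomial $Q$ touches $w$ strictly from below. Then a function
$x_n+\varepsilon_kQ+c_k$ touches $u_k$ from below, relative to $\overline{\{u_k>0\}}$, at a
nearby point. This function increases with $x_n$, so it lies below $u_k$ in a full neighborhood
of that point. The equation and Lemma~\ref{basic}(1) give, in the limit, $\Delta Q\le0$ at an
interior contact point, and $\min\{\Delta Q,\partial_nQ\}\le0$ at a boundary contact point.
Contact from above gives the opposite inequalities. Thus $w$ is a viscosity solution of the
Neumann problem, and its even extension is harmonic \cite[Section~2]{D}. In particular,
$\partial_nw(0)=0$ and $|w-\nabla w(0)\cdot x|\le C|x|^2$. Set
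\[
\xi_k:=\frac{e_n+\varepsilon_k\nabla w(0)}{H(e_n+\varepsilon_k\nabla w(0))}
=e_n+\varepsilon_k\nabla w(0)+O(\varepsilon_k^2).
\]
For each fixed small $r$ and all large $k$, we obtain
\[
(\xi_k\cdot x-Cr^2\varepsilon_k)_+\le u_k\le(\xi_k\cdot x+Cr^2\varepsilon_k)_+\qquad\text{in }B_r .
\]

\step{3}{Conclusion}
Return to the original variables and fix $r\le1/4$ small. Step~2 shows that, for small
$\varepsilon$ and $f\le\varepsilon^2$, flatness $\varepsilon$ in $B_1$ implies flatness
$\varepsilon/2$ in $B_r$, with $\xi$ changed by $O(\varepsilon)$. The rescaled source is
$rf\le(\varepsilon/2)^2$, so this can be iterated at every free boundary point. If $u$ is flat in
$B_1$ and $\varepsilon_0$ is small, it follows that $\{u>0\}\cap B_{3/4}$ is the part of $B_{3/4}$
above a $C^{1,\alpha}$ graph. Moreover, $u$ is uniformly $C^{1,\alpha}$ up to this graph,
$\nabla u$ is close to $\xi$, and $H(\nabla u)=1$ on the graph. The partial hodograph transform
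\cite{KN} turns \eqref{system} into a uniformly elliptic equation with an oblique boundary
condition. Schauder estimates then give smoothness, and $|D^2u|\le C$ in
$\{u>0\}\cap B_{1/2}$. \qed

\end{document}
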